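\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Lifespan of the defocusing nonlinear Schr\"odinger equation with non-decaying initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the energy-subcritical and energy-critical equations
\[
(i\partial_t+\Delta)u=|u|^{p-1}u\quad\text{on } I\times\R^d,
\]
with $p$ odd and with smooth bounded initial data. We prove that the lifespan of a datum equals the least lifespan of its limits at spatial infinity. This gives global solutions for large data that are asymptotically one-dimensional, for arbitrary finite arrangements of straight vortex filaments and, in the subcritical case, for all analytic quasi-periodic data with generic frequencies.
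\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long time existence of solutions to
\begin{equation}\label{nls}
\begin{cases}
(i\partial_t+\Delta)u=|u|^{p-1}u&\text{on } I\times\R^d,\\
u(0)=f\in C_b^\infty(\R^d),
\end{cases}
\end{equation}
where $C_b^\infty$ is the space of smooth functions that are bounded together with all their derivatives. We assume throughout that
\begin{equation}\label{adm}
p\ge3\text{ is an odd integer},\qquad (d-2)(p-1)\le4 .
\end{equation}
Thus $p$ is arbitrary if $d\le2$, $p\in\{3,5\}$ if $d=3$, and $p=3$ if $d=4$. Problem \eqref{nls} has a unique maximal solution in $C([0,T(f));C_b^\infty)$, and we call $T(f)$ the \emph{lifespan} of $f$. Negative times are covered by complex conjugation.

We say that $g$ is a \emph{limit at infinity} of $f$, and write $g\in\omega(f)$, if $f(\cdot+x_n)\to g$ locally uniformly with all derivatives, for some sequence $|x_n|\to\infty$.

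We start with three classes of data to which our main result applies. None of them involves a smallness assumption or a rate of convergence at infinity.

\begin{theorem}\label{special}
Assume \eqref{adm} and let $f\in C_b^\infty(\R^d)$. Then $T(f)=\infty$ in each of the following cases.
\begin{enumerate}
\item[(i)] For every $g\in\omega(f)$ there is a unit vector $\nu$ such that $g$ depends only on $x\cdot\nu$.
\item[(ii)] $f(x)=\Phi(\psi_1(L_1x),\dots,\psi_m(L_mx))$, where $\Phi\in C^\infty(\C^m)$, the maps $L_j:\R^d\to\R^{d_j}$ are linear, $\psi_j\in C_b^\infty(\R^{d_j})$, and $\nabla\psi_j\to0$ at infinity.
\item[(iii)] $(d-2)(p-1)<4$ and $f(x)=\Phi(\Omega x)$, where $\Phi$ is real analytic on $\R^n/\Z^n$, and $\Omega$ lies in a dense $G_\delta$ subset of $\R^{n\times d}$ that depends only on $d,p,n$.
\end{enumerate}
\end{theorem}

Case (i) contains every radial datum, including those for the energy-critical quintic equation on $\R^3$. It also contains the curved fronts $a(h(x))$, where $a\in C_b^\infty(\R)$, $h$ is real, $\nabla h\in C_b^\infty$, and $D^2h\to0$ at infinity. For $p=3$, equation \eqref{nls} is gauge equivalent to the Gross--Pitaevskii equation. Case (ii) then covers any product of finitely many straight vortex filaments and planar dark solitons in $\R^3$, in arbitrary position.

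Theorem \ref{special} follows from the general Theorem \ref{main} below. Before stating it, we recall what is known.

For $f\in H^1$, conservation of energy gives global solutions in the subcritical case. In the critical case this is due to Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT} and to Ryckman and Visan \cite{RV}. For bounded data the mass and the energy are infinite. Since the speed of propagation is unbounded, energy can reach a fixed ball from arbitrarily far away. Whether this can cause blow-up is a basic open question; see Dodson, Soffer, and Spencer \cite{DSS}.

On the line, the cubic case was recently settled by Klaus \cite{Kl} and by Kotani, Wang, Xu, and Zhang \cite{KWXZ}. Both proofs use complete integrability. Without integrability, the global results for non-decaying data that we know of require closeness to a prescribed background. Perturbations of constants with finite relative energy were treated by G\'erard \cite{Ge}, Gallo \cite{Ga}, and Killip, Oh, Pocovnicu, and Visan \cite{KOPV}, and perturbations of planar vortices by Bethuel and Smets \cite{BS}. Klaus and Kunstmann \cite{KK} allowed periodic backgrounds on the line. Oh proved local well-posedness for almost periodic data \cite{Oh1}, and global existence on the line for a class of limit periodic data \cite{Oh2}. For quasi-periodic data in higher dimensions, Xu \cite{Xu} studied the local and weakly nonlinear regimes.

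Our main result identifies the lifespan of an arbitrary datum.

\begin{theorem}\label{main}
Assume \eqref{adm}. For every $f\in C_b^\infty(\R^d)$,
\begin{equation}\label{formula}
T(f)=\min_{g\in\omega(f)}T(g).
\end{equation}
If $T(f)<\infty$, then the minimum is attained at a recurrent datum, that is, at some $g$ with $g\in\omega(g)$.
\end{theorem}

In particular, adding to $f$ an element of $C_b^\infty$ that tends to zero at infinity, however slowly, does not change the lifespan. We do not decide whether every $f\in C_b^\infty(\R^d)$ is global when $d\ge2$. Theorem \ref{main} reduces that question to recurrent data.

The restriction on the power cannot be dropped. For some energy-supercritical powers there are smooth decaying data that blow up \cite{MRRS,BCGS}, and for these $\omega(f)=\{0\}$.

Formula \eqref{formula} is a nonlinear counterpart of the HVZ theorem, in the form which describes the essential spectrum of an operator through its limit operators \cite{GI,LS,RRS}. In that theory, it was long open whether invertibility of each limit operator forces a uniform bound on the inverses. Lindner and Seidel \cite{LiSe} proved that it does. The corresponding issue here is whether bounds on the individual solutions with data in $\omega(f)$ imply a uniform bound.

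The proof has three steps.

\begin{description}
\item[Step 1] On a compact translation invariant set of data, we show that the uniform lifespan is the lifespan of a single element. From a solution that becomes large, we extract a nested family of peaks whose mutual distances depend only on their heights. All these peaks survive in the local limit. We borrow the idea of nesting from \cite{LiSe}, and the selection of the peaks resembles the doubling lemma of \cite{PQS}.

\item[Step 2] We glue the solutions with data in $\omega(f)$ into a bounded function that solves the equation outside a ball. The remainder has finite energy, and we control it by a relative energy as in \cite{Ga,KOPV,KK}.

\item[Step 3] For Theorem \ref{special}(i) we need global existence on the line for every odd power. We measure the energy on long windows, as Dobrushin and Fritz \cite{DF} did for particle systems. High frequencies are controlled by a directional local smoothing estimate \cite{KPV,Doi}. Its multiplier is built from the solution, as in the bilinear virial identities of Planchon and Vega \cite{PV}; we use the energy density of the low frequencies.
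\end{description}

\begin{remark}
Step 1 uses only the local theory. It applies to every dimension, every odd power, and either sign of the nonlinearity.
\end{remark}

\begin{remark}
For $p=3$, the conclusion of Step 3 is contained in \cite{Kl,KWXZ}. Compactness of translates in the local topology is also used in \cite{KWXZ}.
\end{remark}

Section \ref{s:gen} collects the local theory. Section \ref{s:unif} carries out Step 1, Section \ref{s:nonhom} Step 2, and Section \ref{s:line} Step 3. Both theorems are proved in Section \ref{s:end}.

\subsection{Notation}
\begin{itemize}
\item $F(z)=|z|^{p-1}z$ and $G(z)=|z|^{p+1}/(p+1)$. The real differential of $F$ is $F'$, and $z\cdot z'=\operatorname{Re}(z\overline{z'})$ for $z,z'\in\C$.
\item $S(t)f$ is the solution of \eqref{nls}, and $f^y=f(\cdot+y)$.
\item $m_k[u](t,x)=\max_{|\alpha|\le k}|\partial_x^\alpha u(t,x)|$ and $k_0=d+1$. We omit $u$ when it is clear from the context.
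\item $\jb x=(1+|x|^2)^{1/2}$, and $B_r(x)$ is a closed ball.
\item $\rho$ is a metric for $C^\infty_{\rm loc}(\R^d)$. Bounded subsets of $C_b^\infty$ are relatively compact for $\rho$.
\item $A\lesssim B$ means $A\le CB$. The dependence of $C$ is specified in each section.
\end{itemize}

\section{Generalities}\label{s:gen}

Let $(Q_n)_{n\in\Z^d}$ be a smooth decomposition of frequency space into unit cubes. The modulation space $X^s$, $s\geq0$, has the norm $\sum_n\jb n^s\|Q_nf\|_{L^\infty}$, and we put $X=X^0$. For integers $k\ge0$ one has $C_b^{k+d+1}\subset X^k\subset C_b^k$. These spaces are closed under conjugation, $e^{it\Delta}$ is strongly continuous on them, and
\[
\|fg\|_{X^s}\lesssim\|f\|_{X^s}\|g\|_X+\|f\|_X\|g\|_{X^s},\qquad
\|e^{it\Delta}f\|_{X^s}\lesssim\jb t^{d/2}\|f\|_{X^s};
\]
see \cite{BGOR,BO}. The contraction principle and Gronwall's inequality give the following standard result.

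\begin{lemma}\label{local}
For $f\in X$, the equation in \eqref{nls} has a unique maximal solution in $C([0,T(f));X)$, and $T(f)$ is bounded below in terms of $\|f\|_X$. If $\|u\|_X\le A$ on $[0,T]$, then $\|u\|_{X^s}\le C(s,A,T)\|f\|_{X^s}$ on $[0,T]$. Regularity also persists in the presence of a forcing term in $C([0,T];X^s)$.
\end{lemma}

In particular, a bound on $m_{k_0}$ controls all derivatives and allows the solution to be continued.

An \emph{invariant set} is a non-empty bounded set $\K\subset C_b^\infty$ that is closed for $\rho$ and invariant under translations. It is compact. Examples are $\omega(f)$ and the closure $H(f)$ of the set of translates of $f$.

The \emph{uniform lifespan} $T(\K)$ is the supremum of all $T$ such that the solutions with data in $\K$ exist on $[0,T]$ with a common bound on $m_{k_0}$. By Lemma \ref{local}, $T(\K)>0$. For $T<T(\K)$, all derivatives of these solutions are uniformly bounded on $[0,T]\times\R^d$. If $T(\K)<\infty$, there is no common bound on $m_{k_0}$ on $[0,T(\K))\times\R^d$.

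\begin{lemma}\label{limit}
Let $g_n$ be bounded in $C_b^\infty$, let $\rho(g_n,g)\to0$, and let $u_n=S(\cdot)g_n$. Suppose that $t_n<T(g_n)$, $t_n\to t_*<\infty$, and $r_n\to\infty$. Suppose also that, for some $k\ge k_0$, the functions $m_{k+2}[u_n]$ have a common bound on $[0,t_n]\times B_{r_n}(0)$. Then $T(g)>t_*$, and
\[
\partial^\alpha u_n(s_n,x_n)\to\partial^\alpha S(s)g(x)\qquad(|\alpha|\le k)
\]
whenever $s_n\le t_n$ and $(s_n,x_n)\to(s,x)$.
\end{lemma}

\begin{proof}
By the equation, the functions $\partial^\alpha u_n$ with $|\alpha|\le k$ are uniformly Lipschitz in $(t,x)$ on the given cylinders. Every subsequential limit is therefore a classical solution on $[0,t_*]\times\R^d$, and is Lipschitz in time with values in $C_b^k\subset X$. It satisfies Duhamel's formula, because tempered solutions of the linear Cauchy problem are unique. Hence it equals $S(t)g$.
\end{proof}

Applying the lemma to translates of one solution gives
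\begin{equation}\label{easy}
T(\omega(f))\ge T(H(f))=T(f).
\end{equation}
The lemma also shows that, for $T<T(\K)$,
\begin{equation}\label{cont}
g\mapsto S(\cdot)g\quad\text{is continuous from $(\K,\rho)$ to $C^\infty_{\rm loc}([0,T]\times\R^d)$.}
\end{equation}

\section{Uniform estimates on invariant sets}\label{s:unif}

This section is devoted to the following statement.

\begin{proposition}\label{min}
For every invariant set $\K$, one has $T(\K)=\min_{g\in\K}T(g)$.
\end{proposition}

Clearly $T(g)\ge T(\K)$ for $g\in\K$, so we may assume that $T_*=T(\K)<\infty$. In this section all data belong to $\K$.

By Lemma \ref{local}, for $k\ge k_0$ and $A>0$ there is $C(k,A)\ge A$ such that, for $t\le T_*$,
\begin{equation}\label{tame}
m_{k_0}\le A\ \text{ on }[0,t]\times\R^d\quad\Longrightarrow\quad m_k\le C(k,A)\ \text{ on }[0,t]\times\R^d.
\end{equation}
The first lemma localizes \eqref{tame}. A bound on two more derivatives is needed, but it affects only the radius.

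\begin{lemma}\label{loctame}
Given $k\ge k_0$ and $A,B>0$, there is $r=r(k,A,B)$ with the following property. If $t<T_*$, and $m_{k_0}\le A$ and $m_{k+2}\le B$ on $[0,t]\times B_r(x)$, then $m_k(t,x)<C(k,A)+1$.
\end{lemma}

Let $A_0$ be a bound for $m_{k_0}$ on the data in $\K$, and put
\[
k_j=k_0+2j,\qquad B_j=C(k_j,A_j)+1,\qquad A_{j+1}=2B_j,\qquad r_j=r(k_j,A_j,2B_{j+1}).
\]
Then $A_j\to\infty$, and $m_{k_j}<B_j$ at time zero. By the equation, there is $c_j>0$ such that $m_{k_j}(\cdot,x)$ needs time at least $c_j$ to pass from $B_j$ to $2B_j$, as long as $m_{k_{j+1}}(\cdot,x)\le2B_{j+1}$. Define
\[
D_0=1,\qquad D_{j+1}=(1+T_*/c_j)(D_j+r_j).
\]
A point $(t,x)$ with $t<T_*$ is a \emph{$j$-peak} of a solution if
\[
m_{k_0}(t,x)\ge A_j\qquad\text{and}\qquad m_{k_j}\le2B_j\ \text{ on }[0,t]\times B_{D_j}(x).
\]

\begin{lemma}\label{descent}
If $(t,x)$ is a $(j+1)$-peak, then the same solution has a $j$-peak $(t',x')$ with $t'\le t-c_j$ and $|x'-x|\le D_{j+1}$.
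\end{lemma}

\begin{proof}[Proof of Lemma \ref{loctame}]
Suppose that the claim fails for radii tending to infinity. Translate the points $x$ to the origin and pass to a subsequence. Lemma \ref{limit} gives a solution on some $[0,t_*]$, $t_*\le T_*$, with datum in $\K$. It satisfies $m_{k_0}\le A$ everywhere and $m_k(t_*,0)\ge C(k,A)+1$. This contradicts \eqref{tame}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{descent}]
We construct points $(t_i,x_i)$ at which $m_{k_j}\ge2B_j$. The first is $(t_1,x_1)=(t,x)$, which qualifies because $A_{j+1}=2B_j$.

Given $(t_i,x_i)$, let $s_i$ be the first time at which $m_{k_j}(\cdot,x_i)=B_j$. If $m_{k_j}>2B_j$ at some point of the cylinder
\[
\mathcal C_i=[0,s_i]\times B_{D_j+r_j}(x_i),
\]
take that point as $(t_{i+1},x_{i+1})$. Otherwise, stop.

As long as $x_i\in B_{D_{j+1}}(x)$, we have $s_i\le t_i-c_j$. By induction, $0\le s_i\le t-ic_j$ and $|x_i-x|\le(i-1)(D_j+r_j)$. Thus $i\le T_*/c_j$, and every $\mathcal C_i$ lies in $[0,t]\times B_{D_{j+1}}(x)$, where $m_{k_j+2}\le2B_{j+1}$. In particular, the construction stops.

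At the last step, $m_{k_j}\le2B_j$ on $\mathcal C_i$, and $m_{k_j}(s_i,x_i)=C(k_j,A_j)+1$. By Lemma \ref{loctame}, $m_{k_0}>A_j$ at some point of $[0,s_i]\times B_{r_j}(x_i)$. This point is the required $j$-peak.
\end{proof}

\begin{proof}[Proof of Proposition \ref{min}]
Fix $n$. The supremum of $m_{k_n}(t,x)$ over $x\in\R^d$ and over all data in $\K$ is continuous and unbounded on $[0,T_*)$, and it starts below $B_n$. Consider the first time at which it equals $B_n$. By \eqref{tame}, some solution has $m_{k_0}>A_n$ at a point no later than that time. This point is an $n$-peak.

Apply Lemma \ref{descent} $n$ times, and translate the resulting $0$-peak to $x=0$. We obtain $g_n\in\K$ such that
\begin{equation}\label{peaks}
\max\big\{m_{k_0}[S(\cdot)g_n](t,x):\ 0\le t\le T_*-c_j,\ |x|\le D_1+\dots+D_j\big\}\ge A_j
\end{equation}
for all $j<n$. The compact sets in \eqref{peaks} do not depend on $n$, and they stay away from the time $T_*$. By \eqref{cont}, any limit point $g\in\K$ of $(g_n)$ satisfies \eqref{peaks} for every $j$. Hence $T(g)\le T_*$.
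\end{proof}

\section{Non-homogeneous estimates}\label{s:nonhom}

We now show that a datum which is locally close to an invariant set, except in a bounded region, inherits the lower bound on the lifespan.

\begin{proposition}\label{glue}
Let $\K\subset\mathcal B$ be invariant sets and let $T<T(\K)$. There is $\delta>0$ with the following property. If $f\in\mathcal B$ and $\rho(f^y,\K)\le\delta$ for all but finitely many $y\in\Z^d$, then $T(f)>T$.
\end{proposition}

The bounded region is handled by the next lemma.

\begin{lemma}\label{finite}
Let $U$ and $b$ be smooth on $[0,T]\times\R^d$, and bounded together with all their derivatives. Assume that $b$ has compact support and that $w_0\in C_c^\infty$. Then
\begin{equation}\label{weq}
(i\partial_t+\Delta)w=F(U+w)-F(U)-b,\qquad w(0)=w_0,
\end{equation}
has a solution that belongs to $C([0,T];H^k)$ for every $k$.
\end{lemma}

For the critical pairs $(d,p)=(3,5),(4,3)$ we use two published results. Put
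\[
q=\tfrac12(p-1)(d+2),\qquad r=\tfrac{2(d+2)}d,
\]
and let $r'$ be the dual exponent of $r$.
\begin{enumerate}
\item[(A)] \cite{CKSTT,RV} Every datum with $\dot H^1$ norm at most $E$ gives a global solution $v$ of $(i\partial_t+\Delta)v=F(v)$, with $\|v\|_{L^q(\R\times\R^d)}\le L(E)$.
\item[(B)] \cite{TV}, \cite[Theorem 3.8]{KV} For all $E,L$ there is $\varepsilon>0$ with the following property. Let $(i\partial_t+\Delta)w=F(w)+\mathsf e$ on $J=[t_0,t_1]$, with
\[
\|w\|_{L^\infty\dot H^1}\le E,\qquad\|w\|_{L^q_{t,x}}\le L,\qquad\|\nabla\mathsf e\|_{L^1L^2+L^{r'}_{t,x}}\le\varepsilon .
\]
Then the exact solution $v$ with $v(t_0)=w(t_0)$ satisfies $\|v-w\|_{L^q(J\times\R^d)}\le1$.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{finite}]
Equation \eqref{weq} is locally well-posed in $H^k$ for $k>d/2$, with persistence of regularity. It therefore suffices to bound these norms on the part of $[0,T]$ where $w$ exists. Constants may depend on $U,b,w_0,T$.

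\emph{The $H^1$ norm.} Let $\mathcal G=G(U+w)-G(U)-F(U)\cdot w$ and
\[
\mathcal H=\int\tfrac12|\nabla w|^2+\mathcal G-b\cdot w\,dx .
\]
Equation \eqref{weq} is the Hamiltonian flow of $\mathcal H$, so only the explicit dependence on time contributes to its derivative:
\[
\frac{d\mathcal H}{dt}=\int\big(F(U+w)-F(U)-F'(U)w\big)\cdot U_t-b_t\cdot w\,dx .
\]
Using also $\operatorname{Im}(\bar wF(w))=0$, we get
\[
\Big|\frac{d\mathcal H}{dt}\Big|+\Big|\frac d{dt}\|w\|_{L^2}^2\Big|\lesssim1+\int|w|^2+|w|^p\,dx .
\]
Moreover, $|\mathcal G-G(w)|\lesssim|w|^2+|w|^p$. For large $C$, the quantity $\mathcal H+C(1+\|w\|_{L^2}^2)$ is thus comparable to $1+\|w\|_{H^1}^2+\|w\|_{L^{p+1}}^{p+1}$. Gronwall's inequality gives $\|w(t)\|_{H^1}\le E$ for some $E$. If $d=1$, this bounds $w$ in $L^\infty$, and hence in every $H^k$. From now on, $d\ge2$.

\emph{Reduction to a space-time bound.} For an interval $J=[t_0,t_1]$ of length at most one, let
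\[
\mathcal S^k=L^\infty_tH^k\cap L^r_tW^{k,r},\qquad\mathcal N^k=L^1_tH^k+L^{r'}_tW^{k,r'},\qquad Z(J)=\|w\|_{L^q(J\times\R^d)}.
\]
Let $1\le j\le p-1$ and $a_j=j(d+2)/2$, so that $j/a_j+1/r=1/r'$. The Gagliardo--Nirenberg and H\"older inequalities give
\[
\Big\|\prod_{l=0}^j|\partial^{\alpha_l}w|\Big\|_{L^{r'}_{t,x}}\lesssim\|w\|_{L^{a_j}_{t,x}}^j\|w\|_{\mathcal S^k}\qquad\text{if }\sum_l|\alpha_l|\le k .
\]
Here $a_{p-1}=q$. For $j<p-1$ we have $2\le a_j<q$, and we interpolate between $Z(J)$ and $\|w\|_{L^2_{t,x}}\lesssim|J|^{1/2}$. The terms linear in $w$ are placed in $L^1_tH^k$. For some $\vartheta>0$ we obtain
\begin{equation}\label{nl}
\begin{aligned}
\|F(w)\|_{\mathcal N^k}&\lesssim Z(J)^{p-1}\|w\|_{\mathcal S^k},\\
\|F(U+w)-F(U)-F(w)\|_{\mathcal N^k}&\lesssim|J|^\vartheta(1+Z(J))^p\|w\|_{\mathcal S^k}.
\end{aligned}
\end{equation}
Suppose that $Z(J)\le L$. Split $J$ into short intervals on which $Z$ is small, and apply the Strichartz estimates on each. This yields
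\begin{equation}\label{pers}
\|w\|_{\mathcal S^k}\le C(k,L)\big(1+\|w(t_0)\|_{H^k}\big).
\end{equation}
It remains to bound $Z$.

\emph{The space-time bound.} If $d=2$ or $(d,p)=(3,3)$, then $H^1\subset L^q$ and we are done. In the critical cases, suppose that $Z(J)\le L(E)+2$. By \eqref{pers} and \eqref{nl} with $k=1$, the error $\mathsf e=F(U+w)-F(U)-F(w)-b$ satisfies the hypothesis of (B) once $|J|\le\tau$. Here $\tau>0$ does not depend on $t_0$. Then (A) and (B) give $Z(J)\le L(E)+1$. By continuity in $t_1$, this bound holds for every $J$ with $|J|\le\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{glue}]
Fix $\chi\in C_c^\infty$ with $\sum_{y\in\Z^d}\chi(x-y)=1$. For $f\in\mathcal B$ and $y\in\Z^d$, let $g_y\in\K$ be a point nearest to $f^y$. On $[0,T]\times\R^d$ define
\[
U_0(t,x)=\sum_y\chi(x-y)\,(S(t)g_y)(x-y),\qquad h=(i\partial_t+\Delta)U_0-F(U_0).
\]
All derivatives of $U_0$ are bounded, uniformly in $f$.

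We claim that for each $\varepsilon>0$ there is $\delta>0$ such that $\rho(f^y,\K)\le\delta$ implies
\begin{equation}\label{smallerr}
m_{k_0}[h]+m_{k_0}[f-U_0(0)]\le\varepsilon\quad\text{on }[0,T]\times(y+[0,1]^d).
\end{equation}
If not, take counterexamples $f_n,y_n$ with $\rho(f_n^{y_n},\K)\to0$. Along a subsequence, $f_n^{y_n}\to g\in\K$. For each fixed $y$ we have $f_n^{y_n+y}\to g^y\in\K$, so the corresponding nearest points also tend to $g^y$. By \eqref{cont}, the translates by $y_n$ of the functions $U_0$ converge to $S(t)g$ in $C^\infty_{\rm loc}$. The limit is an exact solution with datum $g$, which is a contradiction.

Now let $f$ be as in the statement, so that \eqref{smallerr} holds outside a ball. Choose $\theta\in C_c^\infty$ equal to one on that ball, with $\|\theta\|_{C_b^{k_0}}\lesssim1$. Then $(1-\theta)h$ and $(1-\theta)(f-U_0(0))$ have size $O(\varepsilon)$ in $X$. Consider
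\[
(i\partial_t+\Delta)z=F(U_0+z)-F(U_0)-(1-\theta)h,\qquad z(0)=(1-\theta)(f-U_0(0)).
\]
As long as $\|z\|_X\le1$, we have $\|z(t)\|_X\lesssim\varepsilon+\int_0^t\|z\|_X$, with a constant independent of $f$. For small $\varepsilon$, the solution $z$ therefore exists on $[0,T]$.

The function $U=U_0+z$ satisfies
\[
(i\partial_t+\Delta)U=F(U)+\theta h,\qquad U(0)=f-\theta(f-U_0(0)).
\]
All its derivatives are bounded, by Lemma \ref{local}. Let $w$ be given by Lemma \ref{finite} with $b=\theta h$ and $w_0=\theta(f-U_0(0))$. Then $U+w$ solves \eqref{nls} on $[0,T]$.
\end{proof}

\section{Directional estimates on the line}\label{s:line}

In this section $d=1$, and our goal is the following.

\begin{proposition}\label{line}
For every odd $p\ge3$ and every $f\in C_b^\infty(\R)$, one has $T(f)=\infty$.
\end{proposition}

The density $e=1+\frac12|u_x|^2+G(u)$ satisfies $\partial_te=\partial_x(u_x\cdot u_t)$. For $W\ge1$ and $h\ge0$, put
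\[
[h]_W=\sup_\zeta\frac1W\int h\zeta\,dx,
\]
where $\zeta$ ranges over the translates of $\jb{x/W}^{-2}$. This is comparable to the largest average of $h$ over an interval of length $W$, and the same is true with $\zeta^2$ in place of $\zeta$. Convolution with an integrable kernel is bounded for $[\,\cdot\,]_W$, and
\begin{equation}\label{windows}
[h]_{W'}\lesssim[h]_W\lesssim\frac{W'}W[h]_{W'}\qquad(W\le W').
\end{equation}
Since $|\zeta'|\lesssim\zeta/W$, the conservation law gives
\begin{equation}\label{flux}
[e(t)]_R\le[e(0)]_R+\frac CR\int_0^t\big[|u_x||u_t|\big]_R\,ds .
\end{equation}

We will show that the lifespan is bounded below in terms of $[e(0)]_R$ for large $R$ alone. For this purpose, assume that $\tau<T(f)$ and
\begin{equation}\label{boot}
[e(t)]_R\le E+1\qquad(0\le t\le\tau).
\end{equation}
Implicit constants depend only on $p$ and $E$. The numbers $R,K,M,N\ge1$ are dyadic, and time integrals are taken over $[0,\tau]$.

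Let $P_{\le N}$ have a real, even, smooth symbol that equals one on $[-N,N]$ and is supported in $[-2N,2N]$. Put $P_M=P_{\le M}-P_{\le M/2}$ and
\[
u_M=P_Mu,\quad y_N=u-P_{\le N}u,\quad W_M=\max(R,M),\quad\Lambda_M=\frac{W_M}M,\quad N_0=R^{\frac{p-1}{p+3}}.
\]
For $M\ge2$, let $n_M=\sup_{t\le\tau}[|u_M|^2]_{W_M}$.

By \eqref{boot}, the integral of $e$ over a unit interval is $O(R)$. Since $|\partial_x|u|^{(p+3)/2}|\lesssim e$, we have $\|u\|_{L^\infty}^{(p+3)/2}\lesssim R$. Together with Bernstein's inequality, this gives
\begin{equation}\label{basic}
\|u\|_{L^\infty}^{p-1}\lesssim N_0^2,\qquad\|u\|_{L^\infty}^2\lesssim\frac R{N_0},\qquad\|y_N\|_{L^\infty}^2\lesssim\Lambda_N,\qquad n_M\lesssim M^{-2}.
\end{equation}

We write $\kappa_N(x)=N\kappa(Nx)$, where $\kappa$ is a positive, even, rapidly decreasing function that may change from line to line. A weight $\varpi>0$ is \emph{$N$-slow} if $\varpi(x)\lesssim\jb{N(x-x')}^6\varpi(x')$. For such a weight, $M\ge N$, and $h\ge0$,
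\begin{equation}\label{slow}
\kappa_M*(\varpi h)\lesssim\varpi\,(\kappa_M*h),\qquad\int\varpi\,(\kappa_M*h)\lesssim\int\varpi h .
\end{equation}
Define
\[
\mu_N(t,x)=\sup_{x'}|u(t,x')|\jb{N(x-x')}^{-\frac2{p+1}} .
\]
Then $\mu_N^{p-1}$ and $\mu_N^{p-1}\zeta$ are $N$-slow. For $M\ge N$ we have $|P_{\le M}u|\lesssim\mu_N$ and $\mu_M\le\mu_N\le(M/N)^{2/(p+1)}\mu_M$. The quantities that we need to control are
\[
\beta_N=\Big[\int\mu_N^{p-1}|y_N|^2dt\Big]_{W_N},\qquad\gamma_M=\Big[\int\mu_M^{p-1}|u_M|^2dt\Big]_{W_M}.
\]
The proof rests on three lemmas. The first bounds the nonlinear source.

\begin{lemma}\label{source}
Let $M\ge8pN$, $z=u_M$, and $g=P_MF(u)$. Then
\[
\Big[\int|z||g|+M^{-1}\big(|z_x||g|+|z||g_x|\big)\,dt\Big]_{W_M}\lesssim\beta_N .
\]
\end{lemma}

The second shows that the energy of frequencies $O(N)$ moves with speed $O(N)$, up to controlled errors. Let $\varphi=\psi*\jb\cdot^{-2}$, where $\psi\ge0$ is a non-zero Schwartz function with spectrum in $[-1,1]$. Then $\varphi$ is comparable to $\jb\cdot^{-2}$ and dominates each of its derivatives up to a constant. Put $\varphi_N(x)=N\varphi(Nx)$.

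\begin{lemma}\label{energy}
Let $N\ge N_0$, let $K$ be the least dyadic number with $K\ge8pN$, and put
\[
v=P_{\le K}u,\qquad\sigma=\varphi_N*\big(1+\tfrac12|v_x|^2+G(v)\big).
\]
Then $[\sigma]_W\lesssim1$ for $W\ge R$, and
\begin{equation}\label{dom}
\mu_N^{p+1}\lesssim\sigma+\Lambda_N^{\frac{p+1}2}.
\end{equation}
Moreover, $\partial_t\sigma=\partial_x\mathsf q+\mathsf r$, where
\[
|\mathsf q|\lesssim N\big(\sigma+\Lambda_N^{\frac{p+1}2}\big),\qquad\Big[\int|\mathsf r|\,dt\Big]_{W_N}\lesssim N^2\beta_N .
\]
\end{lemma}

The third is the local smoothing estimate with the moving weight $\sigma$.

\begin{lemma}\label{smooth}
There is a dyadic constant $C_1=C_1(p,E)\ge8p$ such that, for $N\ge N_0$ and $M=C_1N$,
\[
\Big[\int\sigma|u_M|^2dt\Big]_{W_M}\lesssim\Lambda_M(n_M+\beta_N)+\tau\Lambda_M^{\frac{p+1}2}n_M .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{source}]
Let $\ell=P_{\le N}u$. Since $F$ is a polynomial of degree $p$ in $u,\bar u$, we have $z=P_My_N$ and $g=P_M(F(u)-F(\ell))$. Also, $|F(u)-F(\ell)|\lesssim\mu_N^{p-1}|y_N|$. By \eqref{slow}, the integrand is bounded by a multiple of $\mu_N^{p-1}\,(\kappa_M*|y_N|^2)$. Now use \eqref{slow} again, and then \eqref{windows}.
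\end{proof}

\begin{proof}[Proof of Lemma \ref{energy}]
The bound on $[\sigma]_W$ follows from \eqref{boot}. As $v$ has frequencies $O(N)$,
\[
|v(x')|^{p+1}\lesssim(\kappa_N*|v|^{p+1})(x')\lesssim\jb{N(x-x')}^2\sigma(x).
\]
Since $|u-v|^2\lesssim\Lambda_N$, this proves \eqref{dom}.

Write $P=P_{\le K}$. From $v_t=i(v_{xx}-PF(u))$ we get $v_t\cdot(PF(u)-v_{xx})=0$. The stated identity therefore holds with
\[
\mathsf q=\varphi_N*(v_x\cdot v_t),\qquad\mathsf r=\varphi_N*(v_t\cdot D),\qquad D=F(v)-PF(u).
\]
By \eqref{basic}, $|u|^{p-1}\lesssim N^2$, and so $|v_t|^2\lesssim N^2\kappa_N*(|v_x|^2+|u|^{p+1})$. The bound on $\mathsf q$ follows from the Cauchy--Schwarz inequality, $\varphi_N*\kappa_N\lesssim\varphi_N$, and $|u|^{p+1}\lesssim|v|^{p+1}+\Lambda_N^{(p+1)/2}$.

To estimate $\mathsf r$, write $\ell=P_{\le N}u$, $y=y_N$, and $\mu=\mu_N$. Then $v=\ell+Py$ and $PF(\ell)=F(\ell)$. Split $v_t=\alpha+\eta$, where
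\[
\alpha=i(\ell_{xx}-F(\ell)),\qquad\eta=i\big(\partial_x^2Py-P(F(u)-F(\ell))\big).
\]
These satisfy $|\alpha|\lesssim N^2\mu$ and $|\eta|\lesssim N^2\kappa_N*|y|$. Next,
\[
D=\big(F(\ell+Py)-F(\ell)\big)-P\big(F(\ell+y)-F(\ell)\big),
\]
and the part of $D$ that is linear in $y$ is $D_1=F'(\ell)Py-P(F'(\ell)y)$. Taylor's formula and \eqref{slow} give
\[
|D|\lesssim\mu^{p-1}\kappa_N*|y|,\qquad|D-D_1|\lesssim\mu^{p-2}\kappa_N*|y|^2 .
\]
The coefficients of $F'(\ell)$ have frequencies at most $2(p-1)N$, and the symbol of $P$ equals one on $[-K,K]$. Hence $D_1$ has no spectrum in $|\xi|<K-2(p-1)N$. Since $\alpha$ has frequencies at most $2pN$, the product $\alpha\cdot D_1$ has no spectrum in $|\xi|<4pN$. Thus $\varphi_N*(\alpha\cdot D_1)=0$, and
\[
|\mathsf r|\le\varphi_N*\big(|\alpha||D-D_1|+|\eta||D|\big)\lesssim N^2\varphi_N*\big(\mu^{p-1}\kappa_N*|y|^2\big).
\]
The claim follows from \eqref{slow}.
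\end{proof}

\begin{proof}[Proof of Lemma \ref{smooth}]
Let $z=u_M$, $g=P_MF(u)$, $W=W_M$, and $j=\operatorname{Im}(\bar zz_x)$. The momentum identity is
\[
\partial_tj=\partial_x\big(\tfrac12\partial_x^2|z|^2-2|z_x|^2\big)+g\cdot z_x-z\cdot g_x .
\]
Fix a window $\zeta$ of width $W$, and put $a(t,x)=\int_{-\infty}^x\sigma\zeta$, so that $0\le a\lesssim W$. Then
\[
\frac d{dt}\int a\zeta j=2\int(a\zeta)_x|z_x|^2-\frac12\int(a\zeta)_{xxx}|z|^2+\int a\zeta\,(g\cdot z_x-z\cdot g_x)+\int a_t\zeta j .
\]
We have $(a\zeta)_x=\sigma\zeta^2+O(\zeta)$ and $|(a\zeta)_{xxx}|\lesssim N^2\sigma\zeta^2+\zeta$. Integration by parts and Lemma \ref{energy} give
\[
|a_t|=\Big|\mathsf q\zeta-\int_{-\infty}^x\mathsf q\zeta'+\int_{-\infty}^x\mathsf r\zeta\Big|\lesssim N\sigma\zeta+N\Lambda_N^{\frac{p+1}2}+\int|\mathsf r|\zeta .
\]
The weight $\sigma\zeta^2$ is $N$-slow, and $|z|^2\lesssim M^{-2}\kappa_M*|z_x|^2$. Therefore
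\begin{equation}\label{bern}
M^2\int\sigma\zeta^2|z|^2\lesssim\int\sigma\zeta^2|z_x|^2 .
\end{equation}
None of the constants so far depends on $C_1$. For large $C_1$, the errors $N^2\int\sigma\zeta^2|z|^2$ and $N\int\sigma\zeta^2|j|$ are thus absorbed by the term $2\int\sigma\zeta^2|z_x|^2$. Fix such a $C_1$.

Integrate in time, and use Lemmas \ref{source} and \ref{energy} together with $[|z_x|^2]_W\lesssim M^2n_M$. We obtain
\[
\iint\sigma\zeta^2|z_x|^2\lesssim W^2Mn_M+\tau WM^2\Lambda_M^{\frac{p+1}2}n_M+W^2M\beta_N+W^2MN^2\beta_Nn_M .
\]
The four terms come from the boundary values, the remaining pointwise errors, the source $g$, and $\mathsf r$, respectively. By \eqref{basic}, $N^2n_M\lesssim1$. Divide by $WM^2$, apply \eqref{bern}, and take the supremum over $\zeta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{line}]
\emph{High frequencies.} Put
\[
\epsilon_M=M^{-1}(R/W_M)^2,\qquad h_M=\epsilon_M\Lambda_M^{\frac{p-1}4}.
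\]
Since $\|P_Mf\|_{L^\infty}\le C_fM^{-3}$, we can take $R\ge C_1$ so large, depending on $f$, that
\begin{equation}\label{data}
[|P_Mf|^2]_{W_M}\le\epsilon_M^2\qquad(M\ge R).
\end{equation}
The numbers
\[
\mathcal D=\sup_{M\ge2}\frac{n_M}{\epsilon_M^2},\qquad\Gamma=\sup_{M\ge2}\frac{\gamma_M}{h_M^2}
\]
are finite, because all derivatives of $u$ are bounded on $[0,\tau]$. We claim that \eqref{boot} and \eqref{data} imply $\mathcal D\lesssim1$, provided that $\tau$ is small in terms of $p$ and $E$.

For $M>N$ we have $h_M/h_N\le(N/M)(W_N/W_M)^2$. Writing $y_N=\sum_{M>N}u_M$ and using \eqref{windows}, we find
\begin{equation}\label{beta}
\beta_N^{1/2}\lesssim\sum_{M>N}\Big(\frac MN\Big)^{\frac{p-1}{p+1}}\Big(\frac{W_M}{W_N}\Big)^{\frac12}\gamma_M^{1/2}\lesssim\Gamma^{1/2}h_N .
\end{equation}

If $M<C_1N_0$, then $\|u\|_{L^\infty}^2\lesssim\Lambda_M$ by \eqref{basic}. Hence $\gamma_M\lesssim\tau\Lambda_M^{(p-1)/2}n_M$.

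If $M\ge C_1N_0$, put $N=M/C_1$. For $0<\delta<1$,
\[
\mu_M^{p-1}\le(\Lambda_M/\delta)^{\frac{p-1}2}+\delta\Lambda_M^{-1}\mu_N^{p+1}.
\]
By \eqref{dom} and Lemma \ref{smooth},
\[
\gamma_M\lesssim\big(\delta+\tau\delta^{-\frac{p-1}2}\big)\Lambda_M^{\frac{p-1}2}n_M+\delta\beta_N .
\]
Since $h_{M/C_1}\lesssim h_M$, the two cases and \eqref{beta} give
\begin{equation}\label{Gamma}
\Gamma\lesssim\big(\delta+\tau\delta^{-\frac{p-1}2}\big)\mathcal D+\delta\Gamma .
\end{equation}

For $M\le R$, we have $n_M\lesssim\epsilon_M^2$ by \eqref{basic}. For $M\ge R$, we have $W_M=M$ and $h_M=\epsilon_M$. With $z,g,j$ as in the proof of Lemma \ref{smooth},
\[
\frac d{dt}\int\zeta|z|^2=2\int\zeta'j+2\int\zeta\operatorname{Im}(\bar zg).
\]
By \eqref{data} and Lemma \ref{source}, $n_M\lesssim\epsilon_M^2+\tau n_M+\beta_{M/C_1}$. Consequently $\mathcal D\lesssim1+\tau\mathcal D+\Gamma$. Combine this with \eqref{Gamma}, and choose first $\delta$ and then $\tau$ small. The claim follows.

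\emph{The energy.} By the claim and \eqref{windows},
\[
[|u_{xx}|^2]_R^{1/2}\lesssim R+\sum_{M>R}M^2(M/R)^{1/2}R^2M^{-3}\lesssim R .
\]
Also, $[|u|^{2p}]_R\lesssim N_0^2\le R^2$. Hence $[|u_x||u_t|]_R\lesssim R$, and \eqref{flux} gives
\[
[e(t)]_R\le[e(0)]_R+C\tau .
\]
Furthermore, for $M\ge R$,
\[
\|u_M\|_X\lesssim M\|u_M\|_{L^\infty}\lesssim M(MW_Mn_M)^{1/2}\lesssim R^2M^{-1}.
\]
Together with \eqref{basic}, this bounds $\|u\|_X$ in terms of $R$ and $E$.

Suppose now that $[e(0)]_R\le E$ for all large $R$, and fix one such $R\geq C_1$ that satisfies \eqref{data}. There is $\tau_0=\tau_0(p,E)>0$ for which the estimates above improve \eqref{boot} whenever $\tau\le\tau_0$. A continuity argument and Lemma \ref{local} give $T(f)\ge\tau_0$.

\emph{Conclusion.} Let $E=1+\pi\|e(0)\|_{L^\infty}$, so that $[e(0)]_R\le E-1$ for all $R$. For any $t_0<T(f)$, the function $|u_x||u_t|$ is bounded on $[0,t_0]\times\R$. By \eqref{flux}, $[e(t_0)]_R\le E$ for all large $R$. Applying the previous paragraph to $u(t_0)$, we get $T(f)\ge t_0+\tau_0$. As $\tau_0$ does not depend on $t_0$, it follows that $T(f)=\infty$.
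\end{proof}

\section{Lifespan and global well-posedness of defocusing NLS}\label{s:end}

We now combine Propositions \ref{min}, \ref{glue}, and \ref{line}.

\begin{proof}[Proof of Theorem \ref{main}]
By compactness, $\rho(f^y,\omega(f))\to0$ as $|y|\to\infty$. Proposition \ref{glue}, with $\K=\omega(f)$ and $\mathcal B=H(f)$, gives $T(f)\ge T(\omega(f))$. The reverse inequality is \eqref{easy}. Proposition \ref{min} now yields \eqref{formula}.

Suppose that $T(f)<\infty$. Let $\mathfrak F$ be the family of invariant sets $\K\subset\omega(f)$ with $T(\K)=T(f)$. The intersection $\K_0$ of a chain in $\mathfrak F$ is an invariant set, and $T(\K_0)\ge T(f)$. Assume that this inequality is strict, and let $\delta$ be given by Proposition \ref{glue} for $\K_0\subset\omega(f)$ and $T=T(f)$. By compactness, some member of the chain lies within distance $\delta$ of $\K_0$. All its elements then have lifespan greater than $T(f)$, which contradicts Proposition \ref{min}. Thus $\K_0\in\mathfrak F$.

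By Zorn's lemma, $\mathfrak F$ has a minimal element $\K$. By Proposition \ref{min}, there is $g\in\K$ with $T(g)=T(f)$. Then $\omega(g)\subset\K$ and $T(\omega(g))=T(g)$, so $\omega(g)\in\mathfrak F$. Minimality gives $\omega(g)=\K$, and hence $g\in\omega(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{special}]
If a datum depends only on the orthogonal projection of $x$ to a subspace, then its solution is given by the solution on that subspace. Condition \eqref{adm} is preserved when the dimension decreases.

(i) Every $g\in\omega(f)$ is global by Proposition \ref{line}. Now apply \eqref{formula}.

(ii) We use induction on $m$, in all dimensions at once. Constant data are global, which covers $m=0$. After restricting to the orthogonal complement of $\bigcap_j\ker L_j$, we may assume that this intersection is trivial. Let $|x_n|\to\infty$. Along a subsequence, each $L_jx_n$ either converges or tends to infinity, and the latter happens for at least one $j$. For such $j$, the functions $\psi_j(L_j(\cdot+x_n))$ converge to a constant along a further subsequence. Thus every $g\in\omega(f)$ has the same form as $f$, with fewer functions $\psi_j$. We conclude by \eqref{formula}.

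(iii) The case $d=1$ is contained in (i). For $d=2$, and for $(d,p)=(3,3)$, smooth data on a flat torus give global smooth solutions \cite{BGT}. Let $\mathcal A_k$ be the set of functions $\Phi$ on $\R^n/\Z^n$ with $|\partial^\alpha\Phi|\le k^{|\alpha|+1}\alpha!$ for all $\alpha$. These sets are compact in $C^\infty$, translation invariant, and increasing in $k$. Their union is the set of all real analytic functions.

Fix $k$ and a rational matrix $\Omega_0$, and consider the invariant sets
\[
\K=\{\Phi(\Omega_0\,\cdot):\Phi\in\mathcal A_k\},\qquad\mathcal B=\{\Phi(\Omega\,\cdot):\Phi\in\mathcal A_k,\ |\Omega-\Omega_0|\le1\}.
\]
The elements of $\K$ are periodic, so $T(\K)=\infty$ by Proposition \ref{min}. As $\Omega\to\Omega_0$, we have $\rho(\Phi(\Omega\,\cdot),\K)\to0$ uniformly in $\Phi\in\mathcal A_k$. Moreover, each translate of $\Phi(\Omega\,\cdot)$ has the form $\tilde\Phi(\Omega\,\cdot)$ with $\tilde\Phi\in\mathcal A_k$. By Proposition \ref{glue}, $\Omega_0$ has an open neighborhood on which $T(\Phi(\Omega\,\cdot))>k$ for all $\Phi\in\mathcal A_k$.

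The union $\mathcal O_k$ of these neighborhoods over all rational $\Omega_0$ is open and dense. The set $\bigcap_k\mathcal O_k$ has the required property.
\end{proof}

\end{document}
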